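\documentclass[10pt]{amsart}

\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lm}[thm]{Lemma}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}

\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{num}[thm]{}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{thm}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\tN}{\widetilde N}
\newcommand{\tK}{\widetilde K}
\newcommand{\kb}{\bar k}
\newcommand{\Ks}{K^{\mathrm{semi}}}
\newcommand{\Nm}{\mathrm N}
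\newcommand{\dv}{\operatorname{div}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}

\title{Coniveau and strong coniveau on threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the coniveau and strong coniveau filtrations agree on the
integral cohomology of every smooth projective complex threefold.
This settles a case left open by Benoist and Ottem, who showed that they can
differ in dimension four. The proof represents a class by a loop of vector
bundles, turns this loop into a degeneration of curves over a pseudo-finite
field, and concludes by Hilbert's Theorem~90 in the Gersten complex of $K_2$.
\end{abstract}

\maketitle

\section*{Introduction}

There are two ways of saying that a cohomology class on a smooth projective
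complex variety $X$ lives in codimension $c$. It has \emph{coniveau} $\geq c$
if it vanishes outside a closed subset of codimension $\geq c$. It has
\emph{strong coniveau} $\geq c$ if it is a sum of Gysin images of classes on
smooth projective varieties of dimension $\leq \dim X-c$. We get two filtrations
$$
\tN^cH^l(X,\ZZ) \subset N^cH^l(X,\ZZ),
$$
and Deligne's theory of weights shows that they agree after tensoring with
$\QQ$ (\cite[8.2.8]{Del}). Benoist and Ottem discovered in \cite{BeO} that they
differ integrally. They gave examples for all $c \geq 1$ and $l \geq 2c+1$,
including one in the third cohomology of a fourfold.

On a threefold, the only case in doubt is $c=1$, $l=3$. The obstruction of
\cite{BeO} in this degree is the square of the class modulo $2$, which is always
zero on a threefold, and the question remained open (see the introduction of
\cite{Voi}). Voisin proved the equality modulo torsion for rationally connected
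threefolds (\cite{Voi}). Tian, building on work with Koll\'ar \cite{KT},
obtained it in degree $2\dim X-3$, torsion included, for rationally connected
varieties and rationally connected fibrations over a curve (\cite{Tia}; see
\cite{TX} for the latest results in that direction). These proofs smooth
families of curves by attaching free rational curves to them. Our main result
makes no assumption on the threefold:
\begin{thm*}[Th. \ref{thm:main}]
Let $X$ be a smooth projective complex threefold. Then the group
$H^3(X,\ZZ)/\tN^1H^3(X,\ZZ)$ is torsion free, and
$$
\tN^cH^l(X,\ZZ)=N^cH^l(X,\ZZ) \quad \text{for all } c,l.
$$
\end{thm*}
Thus four is the smallest dimension in which the two filtrations differ, and
every torsion class in $H^3$ of a threefold comes from $H^1$ of a smooth
projective surface. In terms of algebraic cycles, the theorem reads as follows:
\begin{cor*}[Cor. \ref{cor:AJ}]
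For any smooth projective complex threefold $X$, there exist a smooth connected
projective curve $B$ and a cycle $\Gamma \in CH^2(B \times X)$ such that
$\Gamma_*H_1(B,\ZZ)=N^1H^3(X,\ZZ)$. The induced map from the Jacobian of $B$
onto the algebraic intermediate Jacobian of $X$ has connected fibres.
\end{cor*}

Let us describe the proof. A loop in the base of a family of vector bundles on
$X$ defines, through $c_2$, a class in $H^3(X,\ZZ)$. This class has strong
coniveau $\geq 1$ when the base is smooth. Fix a prime $p$. We first show that
any $p$-torsion element of $H^3/\tN^1H^3$ comes from a family $\cW$ over a nodal
curve $D$ such that $\cW^{\oplus p}$ extends to a smooth surface containing $D$.

It remains to divide by $p$. For this we extend scalars to a field $k$ having a
cyclic extension $L$ of degree $p$, and we read $\cW^{\oplus p}$ as
$\cW \otimes_k L$. A suitable degeneracy locus is then a family of curves over
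the surface whose components along $D$ are permuted freely by $\Gal(L/k)$. It
follows that the equation of $D$ becomes a norm on this family, over an \'etale
neighbourhood of $D$. When $k$ is pseudo-finite, this norm equation produces a
one-cycle on $X_k$ whose Galois-theoretic Abel--Jacobi invariant recovers the
class we started from. Spreading out the cycle gives the required family with
smooth base.

\subsubsection*{Organization of the paper}
Section 1 reduces the theorem to a statement on vector bundles over nodal curves
(Prop. \ref{prop:represent}). Section 2 constructs the degeneration of curves
(Prop. \ref{prop:degeneration}) and solves the norm equation
(Prop. \ref{prop:norm}). Section 3 contains the computation with residues and
the proofs of the results stated above.

\subsubsection*{Foreword}
Several ideas used below have earlier sources. Scavia and Suzuki \cite{SS}
related strong coniveau to the Abel--Jacobi map over finite fields, and Lemma
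\ref{lm:galois} is a pseudo-finite variant of that relation. Hilbert's
Theorem~90 is applied to the Gersten complex as in the work of Bloch and of
Colliot-Th\'el\`ene and Raskind \cite{CTR}. Lemma \ref{lm:symbol} is an
elementary relative of the local-global principle of Parimala and Suresh
\cite{PS}. The use of degeneracy loci to smooth cycles goes back to Kleiman
\cite{Kle}, and our block matrices are akin to liaison addition of space curves.

To our knowledge, the following two steps are new:
\begin{itemize}
\item A relation of divisibility by $p$ in cohomology is realized by an actual
 isomorphism between $\cW^{\oplus p}$ and a bundle coming from a smooth base.
\item Such an isomorphism is converted, by a Galois twist, into a family of
 cycles with smooth base having the class of $\cW$ itself.
\end{itemize}

\section*{Notations and conventions}

Throughout, $X$ is a smooth connected projective complex threefold with a very
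ample line bundle $\cO(1)$, and $p$ is a prime number. We put
$$
H=H^3(X,\ZZ), \qquad \tN=\tN^1H^3(X,\ZZ).
$$
Varieties are reduced and quasi-projective, possibly reducible. We write $X_T$
for $T \times X$. Homology is integral unless otherwise stated. For
$c \in H^4(X_T,\ZZ)$ and $\ell \in H_1(T)$, we denote by $c/\ell \in H$ the
slant product.

If $Z \subset X_T$ is a flat family of curves, then $\cO_Z$ is a perfect complex
and we put $[Z]=-c_2(\cO_Z)$. This class has supports in $Z$, commutes with base
change, and is the usual cycle class over the smooth locus of $T$.

For an integral variety $W$ over a field $F$, we use the complex
\begin{equation} \tag{$*$} \label{eq:gersten}
K_2(F(W)) \xrightarrow{\ \partial\ } A(W):=\bigoplus_{x \in W^{(1)}} F(x)^\times
 \xrightarrow{\ \dv\ } Z^2(W),
\end{equation}
where $\partial$ is the tame symbol. Elements of $A(W)$ are called \emph{chains}
and are written additively. Suppose $X$ is defined over $F$, and let
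$Z \subset X_Y$ be a flat family of curves over a projective $F$-surface $Y$.
Flat pullback followed by proper pushforward defines a morphism $Z_*$ from the
complex \eqref{eq:gersten} of $Y$ to that of $X_F$
(\cite[(3.4), (3.5), Prop. 4.6]{Ros}). It commutes with extension of scalars.

\tableofcontents

\section{Loops of vector bundles}

\subsection{Definition}

\begin{lm} \label{lm:cylinder}
The group $\tN$ is generated by the classes $[\Gamma]/\ell$, where $T$ is a
smooth variety, $\Gamma \in CH^2(X_T)$ and $\ell \in H_1(T)$. It contains the
product of any class in $H^1(X,\ZZ)$ with a divisor class.
\end{lm}
\begin{proof}
With $T$ projective, the first assertion is \cite[Prop. 1.3]{Voi}. In general,
extend $\Gamma$ to a smooth compactification of $T$. For the second, write the
divisor class as a difference of smooth divisors.
\end{proof}

\begin{num}
We identify the topological K-group $KU^{-1}(X)$ with the kernel of
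$KU^0(S^1 \times X) \rightarrow KU^0(X)$. The formula
$\epsilon(x)=c_2(x)/[S^1]$ defines a homomorphism
$\epsilon:KU^{-1}(X) \rightarrow H$.

Let $T$ be a variety, $\cE$ an algebraic vector bundle on $X_T$, and $\ell$ a
loop based at $t \in T$. We put
$$
\langle \cE,\ell \rangle=[\ell^*\cE]-[\cE_t] \in KU^{-1}(X).
$$
This extends to a bilinear pairing on $K_0(X_T) \times H_1(T)$. The Whitney
formula and Lemma \ref{lm:cylinder} give
\begin{equation} \label{eq:epsilon}
\epsilon\langle \cE,\ell \rangle \equiv c_2(\cE)/\ell \pmod{\tN}.
\end{equation}
Let $\tK \subset KU^{-1}(X)$ be the subgroup generated by the
$\langle \cE,\ell \rangle$ with $T$ smooth.
\end{num}

\begin{lm} \label{lm:KU}
The map $\epsilon$ induces an isomorphism $KU^{-1}(X)/\tK \simeq H/\tN$.
\end{lm}
\begin{proof}
The Atiyah--Hirzebruch spectral sequence gives a filtration
$KU^{-1}(X)=F^1 \supset F^3 \supset F^5$. Its differentials are torsion and
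$H^6(X,\ZZ)$ is torsion free. Hence $F^1/F^3=H^1(X,\ZZ)$, the map $\epsilon$
induces an isomorphism $F^3/F^5 \simeq H$, and $F^5$ is a quotient of
$H^5(X,\ZZ)$. In particular $\epsilon$ is onto.

The Poincar\'e bundle over $\Pic^0(X)$ gives elements of
$\tK \cap \ker \epsilon$ which generate $F^1/F^3$. For $T=X$, the structure
sheaf of the diagonal pairs with $\ell \in H_1(X)$ to give the element of $F^5$
defined by the Poincar\'e dual of $\pm\ell$. Therefore
$\ker \epsilon \subset \tK$. Finally $\epsilon(\tK)=\tN$ by Lemma
\ref{lm:cylinder}, because $c_2(\cO_\Gamma)=-[\Gamma]$ for a subvariety $\Gamma$
of codimension $2$.
\end{proof}

\begin{df} \label{df:bigon}
A \emph{bigon} is a nodal curve $D=D_1 \cup D_2$ obtained by gluing two smooth
connected affine curves at two points $q_1,q_2$. A \emph{fundamental loop}
$\ell$ goes from $q_1$ to $q_2$ in $D_1$ and returns in $D_2$. For a vector
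bundle $\cW$ on $X_D$, we put
$$
\kappa(\cW)=c_2(\cW)/\ell \in H/\tN.
$$
We say that $\cW$ is \emph{$p$-extendable} if there exist a smooth variety $B$,
a morphism $\beta:D \rightarrow B$ and a vector bundle $\cV$ on $X_B$ such that
$\beta^*\cV \simeq \cW^{\oplus p}$.
\end{df}
By Lemma \ref{lm:cylinder}, $\kappa(\cW)$ does not depend on $\ell$. It is
therefore unchanged when finitely many smooth points are removed from $D$.

\subsection{Representation of torsion classes}

\subsubsection{Recollection on semi-topological K-theory}

\begin{num} \label{num:semi}
Let $\mathfrak M$ be the space of locally free quotients of $\cO_X^N$, in the
limit over $N$. It is an increasing union of the analytic spaces of morphisms
from $X$ to Grassmannians. The semi-topological K-theory $\Ks(X)$ of Friedlander
and Walker is the homotopy-theoretic group completion of $\mathfrak M$ for the
direct sum. We use the following facts.
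\begin{enumerate}
\item The natural map from algebraic to topological K-theory factors through
 maps of spectra $K(X) \rightarrow \Ks(X) \rightarrow KU(X)$. The second one is
 induced by regarding a morphism to a Grassmannian as a continuous map
 (\cite{FW2}).
\item The first map is an equivalence with finite coefficients (\cite{FW1}).
\item The map $K_i(X,\ZZ/p) \rightarrow KU^{-i}(X,\ZZ/p)$ is bijective for
 $i \geq \dim X-1=2$ and injective for $i=1$. This is the Quillen--Lichtenbaum
 theorem (\cite[Th. 4.1]{PW}, together with \cite{Voe}).
\end{enumerate}
By the defining property of group completion, $\Ks_1(X)$ is the colimit of the
groups $H_1$ of the components of $\mathfrak M$, the transition maps being given
by the addition of fixed bundles.
\end{num}

\begin{lm} \label{lm:moduli}
Let $x \in KU^{-1}(X)$ satisfy $px \in \tK$. Then there exist a variety $M$, a
vector bundle $\cU$ on $X_M$, a proper surjection $f:M_0 \rightarrow M$ with
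$M_0$ smooth, and a class $\lambda \in H_1(M)$ such that
$$
\langle \cU,\lambda \rangle=x, \qquad p\lambda \in f_*H_1(M_0).
$$
\end{lm}
\begin{proof}
Let $\Phi$ be the cofibre of $\Ks(X) \rightarrow KU(X)$. By (2) and (3), we have
$\pi_2(\Phi;\ZZ/p)=0$. So $\pi_2\Phi$ is $p$-divisible and $\pi_1\Phi$ has no
$p$-torsion. It follows that the kernel of $\Ks_1(X) \rightarrow KU^{-1}(X)$ is
$p$-divisible and that its cokernel has no $p$-torsion.

Write $px=\sum \langle \cE_j,\ell_j \rangle$, with $\cE_j$ a bundle on $X_{T_j}$
and $T_j$ smooth and connected. We may take $T_j$ affine, since a loop can be
moved off a proper closed subset. We may then take $\cE_j$ globally generated,
since $(1-[\cO(1)])^4=0$ in $K_0(X)$. The loops $\ell_j$ now define an element
$y \in \Ks_1(X)$ lifting $px$. By the previous paragraph, $x$ has a lift
$\tilde x \in \Ks_1(X)$ with $p\tilde x=y$.

After adding fixed bundles, $\tilde x$ is represented by a class $\lambda$ such
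that $p\lambda=\sum \ell_j$ in $H_1(\mathfrak M)$. This relation holds already in
a variety $M$ of morphisms from $X$ to a Grassmannian which receives the $T_j$.
Let $\cU$ be the universal quotient. We take for $M_0$ the disjoint union of a
resolution of $M$ and of smooth partial compactifications of the $T_j$ which are
proper over $M$.
\end{proof}

\subsubsection{Descent}

\begin{num}
Let $f:M_0 \rightarrow M$ be a proper surjection of varieties. Let $J$ be the
group of zero-cycles on $M_0$ whose direct image is the zero cycle on $M$. Let
$J_0 \subset J$ consist of those which have degree $0$ on each connected
component. Let $J_1 \subset J_0$ be generated by the cycles
\begin{equation} \label{eq:relation}
a(q_2)-b(q_2)-a(q_1)+b(q_1),
\end{equation}
where $(a,b)$ is a morphism from a smooth connected curve to $M_0 \times_M M_0$,
and $q_1,q_2$ are points of that curve. An element of $J_0$ bounds a singular
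$1$-chain in $M_0$, whose image in $M$ is a $1$-cycle. This defines a
homomorphism $J_0 \rightarrow H_1(M)/f_*H_1(M_0)$.
\end{num}

\begin{lm} \label{lm:descent}
This homomorphism is surjective with kernel $J_1$.
\end{lm}
\begin{proof}
A character of the target is the class of a $\QQ/\ZZ$-torsor on $M$ which is
trivial on $M_0$. By descent along $f$ (\cite[5.3.5]{Del}), these classes
correspond to locally constant cocycles $M_0 \times_M M_0 \rightarrow \QQ/\ZZ$,
modulo coboundaries of locally constant functions on $M_0$.

A cocycle is the same thing as a character of $J$. It is locally constant if and
only if it kills $J_1$, because two points of a connected variety are joined by
a chain of curves. It is the coboundary of a locally constant function if and
only if it kills $J_0$. Thus the dual of our homomorphism is injective, with
image the annihilator of $J_1$.
\end{proof}

\begin{prop} \label{prop:represent}
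Any $p$-torsion element of $H/\tN$ has the form $\kappa(\cW)$, for a bigon $D$
and a $p$-extendable bundle $\cW$ on $X_D$.
\end{prop}
\begin{proof}
By Lemma \ref{lm:KU}, the given element is $-\epsilon(x)$ for some $x$ with
$px \in \tK$. Apply Lemma \ref{lm:moduli}, and choose $j \in J_0$ representing
$\lambda$. By Lemma \ref{lm:descent}, $pj$ is a sum of cycles
\eqref{eq:relation}, attached to pairs $(a_i,b_i)$.

Any two points of an irreducible variety lie in the image of a smooth connected
affine curve. Applying this to a product of curves, we may assume that all the
$(a_i,b_i)$ are defined on a single such curve $D_1$, with the same two distinct
points $q_1,q_2$. Consider the families of zero-cycles $a=\sum a_i$ and
$b=\sum b_i$, and write $\Delta a=a(q_2)-a(q_1)$. Then $\Delta a-\Delta b=pj$.

The cycle $-j-\Delta b$ has degree $0$ on each component of $M_0$, and these
components are irreducible. Changing $D_1$ once more, we can write this cycle as
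$\Delta e$, where $e=\sum e_l$ is a sum of morphisms $D_1 \rightarrow M_0$. Put
$$
y=a+(p-1)b+pe.
$$
This is an effective family of zero-cycles, of degree $\nu$ say, and
\begin{equation} \label{eq:y}
\Delta y=0, \qquad f_*y=p\,f_*(b+e), \qquad \Delta(b+e)=-j.
\end{equation}

Regard $y$ as a morphism $D_1 \rightarrow M_0^\nu$. Then $y(q_2)=\pi y(q_1)$ for
a permutation $\pi$. Let the group $\langle \pi \rangle$ act freely on
$\mathbb G_m$ by roots of unity, and consider the smooth variety
$B=(M_0^\nu \times \mathbb G_m)/\langle \pi \rangle$. The external direct sum of
$\nu$ copies of $f^*\cU$ descends to a bundle $\cV$ on $X_B$. After shrinking
$D_1$, choose a unit $u$ on $D_1$ with $u(q_2)=\pi u(q_1)$. Then $(y,u)$ induces
a morphism $\beta:D_1 \rightarrow B$ with $\beta(q_1)=\beta(q_2)$. By
\eqref{eq:y},
$$
\beta^*\cV \simeq \cW_1^{\oplus p}, \qquad
\cW_1=\bigoplus_i (fb_i)^*\cU \oplus \bigoplus_l (fe_l)^*\cU.
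$$

As $f_*j=0$, a permutation of the summands gives an isomorphism
$\iota:\cW_{1,q_2} \rightarrow \cW_{1,q_1}$. We now have two identifications of
$\cV_{\beta(q_1)}$ with $\cW_{1,q_1}^{\oplus p}$, which differ by an
automorphism $g$. Let $D_2$ be the open subset of the affine line where
$(1-t)+tg$ is invertible, and glue its points $0,1$ to $q_1,q_2$. Extend $\beta$
by a constant map on $D_2$. Extend $\cW_1$ by the constant family $\cW_{1,q_1}$,
glued by the identity at $q_1$ and by $\iota$ at $q_2$. The resulting bundle
$\cW$ satisfies $\beta^*\cV \simeq \cW^{\oplus p}$, the isomorphism over $D_2$
being given by $(1-t)+tg$.

Over a fundamental loop $\ell$, the bundle $\cW$ is the direct image of a
pullback of $\cU$ along a finite covering $\tilde S \rightarrow S^1$. By
\eqref{eq:y}, the map $\tilde S \rightarrow M$ has class $-\lambda$ modulo
$f_*H_1(M_0)$. Direct image along a covering of circles does not change the class
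in $KU^{-1}(X)$: it replaces a clutching automorphism $h$ by the product of
$\mathrm{diag}(h,1,\dots,1)$ with a constant permutation matrix. Thus
$\langle \cW,\ell \rangle \equiv -x$ modulo $\tK$, and \eqref{eq:epsilon}
concludes.
\end{proof}

\section{Degenerations with conjugate components}

From now on, $\cW$ is a $p$-extendable bundle over a bigon $D$. Our goal is to
prove that $\kappa(\cW)=0$.

\subsection{Preliminaries}

\begin{lm} \label{lm:surface}
Without changing $\kappa(\cW)$, we may assume the following:
\begin{enumerate}
\item $D$ is the zero scheme of a function $s$ on a smooth connected affine
 surface $Y$, and $\cW^{\oplus p}$ is the restriction of a bundle $\cV$ on $X_Y$.
\item $\cW$ has rank $r \geq 2$ and determinant $\cO(\delta)$ for an integer
 $\delta$.
\item For $q \in \{q_1,q_2\}$, we have $c_2(\cW_q) \neq 0$, and $\cW_q(m)$ is
 globally generated without higher cohomology for all $m \geq 0$.
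\end{enumerate}
\end{lm}
\begin{proof}
After shrinking $D$, the line bundle $(\det \cW)^{-1}$ is the pullback of a
Poincar\'e bundle over a component of $\Pic(X)$. Add it to $\cW$, together with a
trivial bundle, and multiply $B$ by this component. The determinant is now
trivial, and a large twist gives (2) and (3). These operations preserve
$\kappa(\cW)$ by Lemma \ref{lm:cylinder}.

Multiplying $B$ by an affine space, we make $\beta$ a closed immersion. The
tangent spaces of $D$ at its nodes have dimension $2$. So near the nodes, the
ideal of $D$ contains $\dim B-2$ functions with independent differentials at
both nodes. They cut out the surface $Y$, which we shrink around $q_1,q_2$ to
get (1).
\end{proof}

\begin{num} \label{num:field}
All these data, $X$ included, are defined over a countable algebraically closed
subfield $k_0 \subset \CC$. We keep the same names for their models. Choose
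$t \in \CC$ transcendental over $k_0$, and let $\kb$ be the algebraic closure of
$k_0(t)$ in $\CC$. By theorems of Jarden (\cite[Th. 18.5.6, Th. 18.6.1]{FJ}),
there is $\sigma \in \Gal(\kb/k_0(t))$ whose fixed field $k$ is
\emph{pseudo-finite}. This means that $\Gal(\kb/k) \simeq \hat\ZZ$ and that
every geometrically integral $k$-variety has a $k$-point. Finite extensions of
$k$ are again pseudo-finite, and so have trivial Brauer group.

Let $L \subset L'$ be the extensions of $k$ of degrees $p$ and $p^2$. On objects
defined over $L$, we put $\Nm=1+\sigma+\dots+\sigma^{p-1}$. A nonzero element of
a field $F \supset k$ is called a \emph{norm} if it is a norm from
$F \otimes_k L$. A closed point of a $k$-variety is called \emph{split} if its
residue field contains $L$.

If $U$ is a finite dimensional vector space over a finite extension $F/k$, then
$U$ is Zariski dense in
$U \otimes_k \kb=\prod_{\tau:F \rightarrow \kb} U \otimes_{F,\tau} \kb$. We can
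therefore choose an element of $U$ whose conjugates satisfy jointly any given
nonempty open condition. The word \emph{general} is used in this sense.
\end{num}

\begin{lm} \label{lm:curve}
Let $T$ be a smooth connected projective curve over $k$ and
$w \in k(T)^\times$. If $p$ divides the order of $w$ at every non split point,
then $w$ is a norm.
\end{lm}
\begin{proof}
The hypothesis says that the cyclic algebra $(L/k,\sigma,w)$ has no residues, so
that its class lies in $\Br(T)$. Let $k'$ be the field of constants of $T$. Then
$\Br(k')=0$, and torsors under the Jacobian of $T$ over $k'$ are trivial. The
Hochschild--Serre spectral sequence gives $\Br(T)=0$.
\end{proof}

\subsection{The family of curves}

Let $S$ be the semi-local scheme of $Y_k$ at $q_1,q_2$, and let $S_0 \subset S$
be defined by $s=0$.

\begin{prop} \label{prop:degeneration}
There exists a flat family of curves $Z \subset X_S$ which, together with
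$Z_0=Z \times_S S_0$, has the following properties.
\begin{enumerate}
\item Over $\kb$, the scheme $Z_0$ is a finite union of families of curves
 smooth over $S_0$, called \emph{sheets}. They are the $p$ conjugates of the
 degeneracy locus $C$ of $r-1$ sections of $\cW_L$, and some complete
 intersections of two sections of powers of $\cO(1)$.
\item A closed point $z$ of $Z_{\kb}$ lies on one or two sheets. In the first
 case, $Z_0$ is equal to this sheet near $z$. In the second, there are relative
 coordinates $x_0,x_1,x_2$ on $X_S$ at $z$ such that the two sheets and $Z_0$
 have ideals
 $$
 (s,x_0,x_1), \quad (s,x_0,x_2), \quad (s,x_0,x_1x_2),
 $$
 and on $Z$ the function $s$ is a unit multiple of $x_1x_2$.
\item The stabilizer in $\Gal(\kb/k)$ of a sheet, or of an unordered pair of
 sheets which meet, is contained in $\Gal(\kb/L)$.
\end{enumerate}
\end{prop}
\begin{proof}
Conditions of general position are imposed on the two closed fibres. They
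propagate over $S_0$ or $S$ by properness. The sections involved lift from the
closed fibres by cohomology and base change.

\emph{Step 1: the curve $C$.}
Choose $r-1$ general sections of $\cW_L$ over $S_{0,L}$. By Lemma
\ref{lm:surface}(3), their rank drops by exactly one along a family of curves
$C$ smooth over $S_{0,L}$, and nowhere else. We get an exact sequence
\begin{equation} \label{eq:EN}
0 \rightarrow \cO^{r-1} \rightarrow \cW_L \rightarrow I_C(\delta) \rightarrow 0.
\end{equation}
The $p$ conjugates of $C$ are pairwise disjoint, being curves in general
position in a threefold. Hence $C \rightarrow X_{S_0}$ is a closed immersion. We
denote its image by $C^+$.

\emph{Step 2: auxiliary surfaces.}
Write $L=k(\theta)$. Take $d_0$ large and put $d=p^2d_0$. For
$1 \leq i \leq p-1$, choose a general $\varphi_i \in H^0(X_{L'},\cO(d_0))$, and
let $f_i \in H^0(X_k,\cO(d))$ be the product of its conjugates $\varphi_i^\tau$,
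$\tau \in \Gal(L'/k)$. In the closed fibres, the surfaces $\varphi_i^\tau=0$
have simple normal crossings and are transverse to $C^+$, and no two of them
meet on $C^+$. As $d$ is large, the section $-f_i/\theta$ on $C \simeq C^+$
lifts to $g_i \in H^0(X_{S_0},\cO(d))$. Thus
$$
h_i:=f_i+\theta g_i \in H^0(I_C(d)).
$$
We take $g_i$ general among these lifts.

Then the surfaces $\varphi_i^\tau=0$ and $g_l=0$ together have simple normal
crossings in the closed fibres. Outside $C^+$ this is Bertini's theorem, since
$I_{C^+}(d)$ is globally generated. On $C^+$, the section $g_i$ vanishes only
where $f_i$ does. Exactly two of the surfaces pass through such a point. They
are transverse there, because $dg_i$ can be changed by any covector conormal
to $C^+$.

\emph{Step 3: the matrix over $S_0$.}
Regard \eqref{eq:EN} as a sequence of modules over $X_{S_0}$. Its middle term is
$\cW \otimes_k L \simeq \cW^{\oplus p} \simeq \cV|_{S_0}$. The sections
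$\theta^{i-1}h_i$ lift to $\cW_L(d-\delta)$, as $d$ is large. We obtain a
morphism
$$
\Psi_0:\cE=\cO^{p(r-1)} \oplus \cO(\delta-d)^{p-1} \longrightarrow \cV|_{S_0}
$$
between bundles of ranks $pr-1$ and $pr$. Its cokernel $Q$ is the quotient of
$I_C(\delta)$ by the $p-1$ sections $\theta^{i-1}h_i$. Let $Z_0$ be defined by
the maximal minors of $\Psi_0$, that is by the first Fitting ideal of $Q$. We
compute this ideal over $\kb$ at a closed point $z$.

Suppose $z \notin C^+$. In the basis $1,\theta,\dots,\theta^{p-1}$, the module
$Q$ is presented by a bidiagonal $p \times (p-1)$ matrix whose $i$-th column has
entries $f_i,g_i$. Its maximal minors are
$$
f_1 \cdots f_j\,g_{j+1} \cdots g_{p-1}, \qquad 0 \leq j \leq p-1.
$$
If no $g_l$ or no $f_i$ vanishes at $z$, one of them is a unit. Otherwise, as at
most three of our surfaces contain $z$, either exactly one $g_l$ or exactly one
$\varphi_i^\tau$ vanishes at $z$. The ideal is then, respectively,
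$$
(g_l,\ f_1 \cdots f_l) \qquad \text{or} \qquad
(\varphi_i^\tau,\ g_i \cdots g_{p-1}),
$$
and $Q$ has two generators. So $Z_0$ has the form required in (2), with sheets
$$
R_{il}^\tau=\{\varphi_i^\tau=g_l=0\}, \qquad i \leq l.
$$

Suppose now that $z$ lies on a conjugate of $C$, say on $C$ itself, with ideal
$I$. Let $\theta_1=\theta,\theta_2,\dots,\theta_p$ be the conjugates of $\theta$.
Near $z$, the module $I_C$ becomes $I \oplus \cO^{p-1}$ over $\kb$, and the
$i$-th relation is
$$
h_iv_i+g_iv'_i, \qquad v_i=(\theta_j^{i-1})_j, \quad
v'_i=\big(\theta_j^{i-1}(\theta_j-\theta)\big)_j.
$$
The $v'_i$ form a basis of $0 \oplus \kb^{p-1}$, and the first coordinate of
$v_i$ is nonzero. Since all $h_l$ lie in $I$, the relations with $g_l(z) \neq 0$
allow us to eliminate the corresponding $v'_l$. If no $g_i$ vanishes at $z$, we
get $Q \simeq I$, so $Z_0=C$ near $z$.

Otherwise exactly one $g_i$ vanishes at $z$, and $Q$ is the quotient of
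$I \oplus \cO$ by an element $(uh_i,g')$, with $u$ a unit and $g' \equiv g_i$
modulo $h_i$. By Step 2, we can write $I=(h_i,x_1)$, and $h_i,x_1,g_i$ are
relative coordinates. Eliminating the generator $h_i$ of $I$, we see that $Q$ has
two generators and Fitting ideal $(h_i,x_1g_i)$. This is again the required
form, with sheets $C$ and one of the $R_{ii}^\tau$.

We have proved (1). For (3), the assertion on single sheets is clear. Two
conjugates of $C$ do not meet, and an element stabilizing a pair
$\{C^\tau,R_{il}^{\tau'}\}$ fixes $C^\tau$. If $\sigma^m$ stabilizes a pair of
sheets $R_{il}^\tau$, then $\sigma^{2m}$ fixes both. So $p^2$ divides $2m$, and
$p$ divides $m$.

\emph{Step 4: smoothing.}
Lift $\Psi_0$ to $\Psi:\cE \rightarrow \cV$ over $S$, and let $Z$ be its
degeneracy locus. At a closed point $z$ of $Z_{\kb}$, the module $Q$ has two
generators. Hence $\Psi$ is locally the direct sum of an isomorphism and of a
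column $(F_0,F_1)$, whose entries define $Z$. They form a regular sequence on
the fibre, so $Z$ is flat over $S$.

At each of the finitely many closed points lying on two sheets, we can arrange
that $F_0 \equiv x_0$ modulo $s$ and $F_1=x_1x_2+sc$. Replacing $\Psi$ by
$\Psi+s\Psi'$ adds to $c(z)$ an entry of the matrix $\Psi'(z)$. The bundle
$\cE^\vee \otimes \cV$ is globally generated, so a general $\Psi'$ makes $c$ a
unit at all these points. This completes the proof of (2).
\end{proof}

\subsection{The norm equation}

\begin{num} \label{num:V}
By (2), each sheet is a Cartier divisor on $Z_{\kb}$, and their sum is the
divisor of $s$. Let $V$ be the sum of $C$ and of the $R_{il}^\tau$ with
$\tau \in \Gal(L'/L)$. It is a Cartier divisor on $Z_L$, and
\begin{equation} \label{eq:NV}
\Nm V=\dv(s).
\end{equation}
The sheets spread out over a neighbourhood of the nodes in $D_{\kb}$. Choose a
fundamental loop $\ell$ in the complex points of this neighbourhood. We have
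$[C]=c_2(\cW)$ by \eqref{eq:EN}, while $[R_{il}^\tau]$ is pulled back from $X$.
Therefore
\begin{equation} \label{eq:classV}
[V]/\ell=c_2(\cW)/\ell.
\end{equation}
\end{num}

\begin{prop} \label{prop:norm}
There exists an \'etale morphism $S' \rightarrow S$, with a section over $S_0$,
such that $s$ is a norm at every generic point of $Z \times_S S'$.
\end{prop}
\begin{proof}
Over $\cO_Z[1/s]$, consider the cyclic algebra generated by $L$ and an element
$\varpi$, with $\varpi^p=s$ and $\varpi x=\sigma(x)\varpi$. Locally on $Z$, the
divisor $V$ has an equation $a$, and $(a^{-1}\varpi)^p=s/\Nm(a)$ is a unit by
\eqref{eq:NV}. The subalgebra generated by $\cO_Z \otimes L$ and $a^{-1}\varpi$
does not depend on $a$. So the cyclic algebra extends to an Azumaya algebra
$\cA$ of degree $p$ on $Z$, which is split over $Z_L$.

We claim that $\cA$ is split over $Z_0$. Let $Z^\nu$ be the disjoint union of
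the sheets, let $\Sigma \subset Z_0$ be the union of their pairwise
intersections, and let $\Sigma^\nu \subset Z^\nu$ be its preimage. These schemes
are defined over $k$, and $Z_0$ is obtained by pinching $Z^\nu$ along
$\Sigma^\nu \rightarrow \Sigma$. By Proposition \ref{prop:degeneration}(3), both
$Z^\nu$ and $\Sigma$ admit a $k$-morphism to $\operatorname{Spec} L$. Each of
them therefore carries an $\cA$-module which is locally free of rank $p$. On
$\Sigma^\nu$, the two modules differ by a line bundle. This line bundle is
trivial, since $\Sigma^\nu$ is finite over $S_0$ and hence semi-local. By Milnor
patching (\cite[Th. 2.2]{Fer}), the modules glue to a bundle $\cF$ on $Z_0$ with
$\cA|_{Z_0} \simeq \mathcal End(\cF)$.

Let $P \rightarrow Z$ be the Severi--Brauer scheme of $\cA$. Let $T$ be the
$S$-scheme parametrizing sections of $P$ over the fibres of $Z \rightarrow S$;
it is open in a Hilbert scheme. These fibres are curves and $p \geq 2$. So for
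$m$ large, $\cF(m)$ has a nowhere vanishing section and has no $H^1$ on the
closed fibres. This gives a section of $P$ over $Z_0$, whose normal bundle
$\cF(m)/\cO$ has no $H^1$ on the closed fibres either. In other words, we have
an $S$-morphism $S_0 \rightarrow T$ along which $T$ is smooth over $S$.

The conormal module of $S_0$ in $T \times_S S_0$ is free. Lift a basis to
functions on an affine neighbourhood in $T$. Near $S_0$, their zero scheme $S'$
is \'etale over $S$. By construction $P$ has a section over $Z \times_S S'$, so
the cyclic algebra splits at the generic points of that scheme.
\end{proof}

\begin{num} \label{num:compact}
Spread out $S'$ to a $k$-surface and take the component containing the section.
Compactify it, resolve the rational map to the Hilbert scheme of $X_k$, and
resolve the divisor of $s$, without modifying the surface near $q_1,q_2$. We
obtain a smooth projective geometrically connected $k$-surface $\bar Y$ and a
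flat family of curves $\bar Z \subset X_{\bar Y}$ such that:
\begin{itemize}
\item The support $E$ of $\dv(s)$ has simple normal crossings. The smooth
 completions $\bar D_1,\bar D_2$ of $D_1,D_2$ are components of multiplicity
 one of $\dv(s)$, and they cross at $q_1$ and $q_2$.
\item Over the generic points of the $\bar D_i$, the family $\bar Z$ agrees
 with $Z_0$.
\item The function $s$ is a norm at every generic point of $\bar Z$.
\end{itemize}
\end{num}

\section{Residues and Galois descent}

\subsection{The class of a chain}

\begin{num} \label{num:gamma}
Fix an integer $n \geq 1$ and put $\Lambda=\ZZ/n$. We trivialize Tate twists by
roots of unity in $k_0$. The group $\Gal(\kb/k)$ acts trivially on
$H^3_{\text{\'et}}(X_{\kb},\Lambda)=H^3(X,\Lambda)$. Let $\tN_n$ be the image of
$\tN$ in this group.

Let $\cH$ be the colimit of the groups $H^3(U,\Lambda)$, where $U$ runs over the
open subsets of $X_{\kb}$ with complement of codimension $\geq 2$. By purity, we
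have an exact sequence
$$
0 \rightarrow H^3(X,\Lambda) \rightarrow \cH \xrightarrow{\ \rho\ }
 Z^2(X_{\kb}) \otimes \Lambda.
$$
Taking the Gysin image of the Kummer class of a function defines a Galois
equivariant map $\gamma:A(X_{\kb}) \rightarrow \cH$. It satisfies
$$
\gamma \circ \partial=0, \qquad \rho \circ \gamma=\pm \dv.
$$
These identities follow from the coniveau exact couple \cite{BlO} and from the
description of its differentials by residues and transfers, compatibly with
symbols (see \cite[Prop. 2.7 and \S 2.3]{Deg}).

We call a chain \emph{closed} if its divisor is divisible by $n$. For a closed
chain $h$ on $X_{\kb}$, the class $\gamma(h)$ belongs to $H^3(X,\Lambda)$.
\end{num}

\begin{lm} \label{lm:sweep}
Let $T$ be a reduced projective curve over $\kb$ and $Z \subset X_T$ a flat
family of curves. Let $\psi$ consist of a nonzero rational function on each
component of $T$, with total divisor divisible by $n$. Let
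$[\psi] \in H_1(T,\Lambda)$ be the class dual to its Kummer class. Then
$\gamma(Z_*\psi)=\pm[Z]/[\psi]$.
\end{lm}
\begin{proof}
Let $T_0 \subset T$ be a finite set containing the singular points and the zeros
and poles of $\psi$. The class $[\psi]$ is characterized by its image in
$H_1(T,T_0;\Lambda)=H^1(T-T_0,\Lambda)$, which is the Kummer class. It is enough
to prove the equality in $\cH$, so we may remove from $X$ the curves $Z_t$,
$t \in T_0$. Over the remaining open set, $Z$ is proper and lies above $T-T_0$.
Both sides are then the direct image of the product of the cycle class of $Z$
with the Kummer class.
\end{proof}

\begin{num} \label{num:uv}
We apply this lemma twice. First, let $\psi$ be a closed chain on
$\bar Y_{\kb}$. Since $H_1(\bar Y,\Lambda)=H_1(\bar Y) \otimes \Lambda$ and
$\bar Y$ is smooth, Lemma \ref{lm:cylinder} gives
\begin{equation} \label{eq:smooth}
\gamma(\bar Z_*\psi) \in \tN_n.
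\end{equation}

Second, the Jacobians of the $\bar D_i$ over $k_0$ are divisible. So there are
functions $u_i$ and divisors $\mathfrak b_i$ on $\bar D_i$, defined over $k_0$,
such that
$$
\dv(u_1)=q_2-q_1+pn\,\mathfrak b_1, \qquad \dv(u_2)=q_1-q_2+pn\,\mathfrak b_2.
$$
The pair $u=(u_1,u_2)$ is a chain on $\bar Y$ with divisor $pn\,\mathfrak b$,
where $\mathfrak b=\mathfrak b_1+\mathfrak b_2$.

Let $\bar D$ be the union of $\bar D_1$ and $\bar D_2$ glued at $q_1,q_2$ only.
The class $[u] \in H_1(\bar D,\Lambda)$ is equal to $\pm\ell$ modulo the homology
of the smooth curves $\bar D_i$. The closure of each sheet is flat over
$\bar D$. Summing over the sheets of $V$, we get a closed chain
$v=V_*u \in A(X_L)$. By \eqref{eq:NV}, \eqref{eq:classV} and Lemma
\ref{lm:sweep}, it satisfies
\begin{equation} \label{eq:v}
\Nm v=\bar Z_*u, \qquad \gamma(v) \equiv \pm\, c_2(\cW)/\ell \pmod{\tN_n}.
\end{equation}
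\end{num}

\begin{lm} \label{lm:galois}
Let $h \in A(X_{\kb})$ be such that $(\sigma-1)h$ is closed. Then
$\gamma((\sigma-1)h)$ belongs to $\tN_n$.
\end{lm}
\begin{proof}
The cycle $\dv(h)$ is Galois invariant modulo $n$, so it is congruent to a cycle
$c \in Z^2(X_k)$. As $\rho\gamma(h)=\pm c$, the class of $c$ in
$H^4(X_{\kb},\Lambda)$ vanishes. The Hochschild--Serre spectral sequence then
attaches to $c$ its Abel--Jacobi invariant in
$$
H^1\big(k,H^3(X,\Lambda)\big)=\Hom\big(\Gal(\kb/k),H^3(X,\Lambda)\big).
$$
By the description of this invariant as an extension class
(\cite[Lemma 9.4]{Jan}), its value at $\sigma$ is $\pm(\sigma-1)\gamma(h)$.

The field $k$ is algebraic over $k_0(t)$. Hence $c$ spreads out to a cycle
$\Gamma$ on $X_B$, where $B$ is a smooth connected $k_0$-curve with
$k_0(B) \subset k$. By functoriality, the Abel--Jacobi invariant of $c$ factors
through the homomorphism $\pi_1(B) \rightarrow H^3(X,\Lambda)$ which the Leray
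spectral sequence attaches to $[\Gamma]$. Over $\CC$, this homomorphism sends a
loop $\ell'$ to $\pm[\Gamma]/\ell'$. Its image lies in $\tN_n$ by Lemma
\ref{lm:cylinder}.
\end{proof}

\subsection{Computations}

\begin{lm} \label{lm:symbol}
There exist $w \in k(\bar Y)^\times$ and $\psi \in A(\bar Y_L)$ such that
$$
\partial\{s,w\}=u+\Nm\psi.
$$
\end{lm}
\begin{proof}
Let $t_1,t_2$ be equations of $\bar D_1,\bar D_2$ near the two nodes. Consider
the Cartier divisor $\mathfrak q$ on $E$, supported on $\{q_1,q_2\}$, with
equation $t_1+t_2^{p-1}$ at $q_1$ and $t_1^{p-1}+t_2$ at $q_2$. Its restriction
to $\bar D_i$ has degree $p$ and is congruent to $\dv(u_i)$ modulo $p$.

Let $\mathfrak q_0$ be the divisor on $E$ supported at $q_1$ with equation
$t_1+t_2$. Then $p\mathfrak q_0-\mathfrak q$ defines a $k$-point of the
connected group $\Pic^0_E$. The norm from the Weil restriction of
$\Pic^0_{E_L}$ to $\Pic^0_E$ is surjective with connected kernel, so it is
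surjective on $k$-points. Brauer groups of finite extensions of $k$ vanish, so
points of these Picard schemes are represented by line bundles. We conclude that
$\cO_E(-\mathfrak q)$ is the norm of a line bundle $\cL_0$ on $E_L$.

Let $\cL$ be a sufficiently ample line bundle on $\bar Y$, and let $a$ be a
general section of $\cL_0 \otimes \cL$ on $E_L$. Its zeros avoid the singular
points of $E$ and the zeros of its other conjugates. Hence all zeros of $\Nm(a)$
are split. Multiply $\Nm(a)$ by the canonical section of $\cO_E(\mathfrak q)$,
and lift the result to $F \in H^0(\bar Y,\cL^p)$. Choose
$G \in H^0(\bar Y,\cL)$ vanishing on no component of $E$, and put $w=F/G^p$. We
apply Lemma \ref{lm:curve} to the residues of $\{s,w\}$.

Along a curve not contained in $E \cup \{F=0\}$, the residue is a $p$-th power,
hence a norm. Along a component of $\{F=0\}$, it is a power of $s$. Such a
component meets $E$ only at split points and possibly at $q_1,q_2$. At these two
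points, $\{F=0\}$ is smooth and $s$ has order $1+(p-1)=p$ on it. So this residue
is a norm.

Along a component of $E$, the residue is a power of $w$. The divisor of $w$ on
this component is congruent modulo $p$ to the restriction of $\mathfrak q$ plus
split points. So the residue is a norm, except on $\bar D_1$ and $\bar D_2$.
There it is $u_i^{\pm 1}$ times a norm, with the same sign for $i=1,2$. It
remains to replace $w$ by $w^{-1}$ if necessary.
\end{proof}

\begin{prop} \label{prop:vanishing}
For any $p$-extendable bundle $\cW$ over a bigon, $\kappa(\cW)=0$.
\end{prop}
\begin{proof}
We keep the preceding notations. The function $s$ is a norm at the generic
points of $\bar Z$, so $\bar Z_*\{s,w\}=\Nm\xi$ for some $\xi \in K_2(L(X))$.
Apply $\partial$. By Lemma \ref{lm:symbol} and \eqref{eq:v}, we get
$$
\Nm(\partial\xi-v-\bar Z_*\psi)=0 \quad \text{in} \quad
A(X_L)=\bigoplus_{x \in X_k^{(1)}} (k(x) \otimes_k L)^\times.
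$$
Hilbert's Theorem~90 gives $h \in A(X_L)$ such that
\begin{equation} \label{eq:H90}
v=\partial\xi-\bar Z_*\psi-(\sigma-1)h.
\end{equation}

On the other hand, taking divisors in Lemma \ref{lm:symbol} gives
$\Nm(n\mathfrak b+\dv\psi)=0$. The group $Z^2(\bar Y_L)$ is a permutation module
for $\Gal(L/k)$, so
$$
n\mathfrak b+\dv\psi=(\sigma-1)\mathfrak d
$$
for some zero-cycle $\mathfrak d$. Subtracting a multiple of the rational point
$q_1$, we may assume that $\mathfrak d$ has degree $0$. The Chow group of
zero-cycles of degree $0$ on $\bar Y_{\kb}$ is divisible. So there is a chain
$\chi \in A(\bar Y_{\kb})$ with $\dv\chi \equiv \mathfrak d$ modulo $n$, and the
chain $\psi'=\psi-(\sigma-1)\chi$ is closed. Equation \eqref{eq:H90} becomes
$$
v=\partial\xi-\bar Z_*\psi'-(\sigma-1)(h+\bar Z_*\chi).
$$
The chains $v$, $\partial\xi$ and $\bar Z_*\psi'$ are closed, hence so is the
last term. Now $\gamma$ kills $\partial\xi$. It sends the two other terms on the
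right into $\tN_n$, by \eqref{eq:smooth} and Lemma \ref{lm:galois}. Thus
$\gamma(v) \in \tN_n$.

The group $H/n$ injects into $H^3(X,\Lambda)$, so \eqref{eq:v} shows that
$\kappa(\cW)$ is divisible by $n$ in $H/\tN$. This group is finitely generated
and $n$ is arbitrary. Therefore $\kappa(\cW)=0$.
\end{proof}

\subsection{The two filtrations}

\begin{thm} \label{thm:main}
Let $X$ be a smooth projective complex threefold. Then
$H^3(X,\ZZ)/\tN^1H^3(X,\ZZ)$ is torsion free, and
$\tN^cH^l(X,\ZZ)=N^cH^l(X,\ZZ)$ for all $c,l$.
\end{thm}
\begin{proof}
Propositions \ref{prop:represent} and \ref{prop:vanishing} show that $H/\tN$ has
no $p$-torsion, for every prime $p$. Its subgroup $N^1H^3(X,\ZZ)/\tN$ is torsion
by \cite[8.2.8]{Del}, so it is zero.

The remaining cases are classical, and we may assume $c \geq 1$. Both groups
vanish for $l<2c$, and both are generated by cycle classes for $l=2c$. For
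$l \geq c+3$, the Lefschetz hyperplane theorem shows that all of $H^l(X,\ZZ)$
comes from a smooth complete intersection of codimension $c$.
\end{proof}

\begin{cor} \label{cor:AJ}
There exist a smooth connected projective curve $B$ and
$\Gamma \in CH^2(B \times X)$ such that $\Gamma_*H_1(B)=N^1H^3(X,\ZZ)$. The
Abel--Jacobi map $J(B) \rightarrow J^3(X)$ has connected kernel, and its image is
the algebraic intermediate Jacobian, that is, the image of the algebraically
trivial one-cycles.
\end{cor}
\begin{proof}
By the theorem and Lemma \ref{lm:cylinder}, finitely many cycles over smooth
connected projective bases generate $N^1H^3(X,\ZZ)$. Take their sum over the
product of the bases, and restrict it to a smooth complete intersection curve
$B$. The Lefschetz hyperplane theorem gives the first assertion. The group
$\Gamma_*H_1(B)$ contains the corresponding group for any other family, which
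identifies the image of $J(B)$. The group of components of the kernel is the
torsion of the cokernel of $H_1(B) \rightarrow H/H_{\mathrm{tors}}$. This
cokernel is $H/\tN$, which is torsion free.
\end{proof}

\begin{rem}
The dimension of $X$ enters in three places: Lemma \ref{lm:KU}, the range of the
comparison in \ref{num:semi}(3), and the fact that the degeneracy loci of
Section 2 are curves. The argument stops at the first of these for the fourfold
of \cite{BeO}. There, the class has nonzero square modulo $2$, so it does not
lift to topological K-theory.
\end{rem}

\end{document}
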